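\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Navier--Stokes--Fourier system with unbounded densities]{Well-posedness for viscous heat-conducting gases with unbounded densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes--Fourier system; unbounded density; discontinuous density; uniqueness; monotonicity formula.}

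\begin{abstract}
We study the Navier--Stokes--Fourier system for an ideal gas on $\T^d$, with an initial density which is bounded from below, but need not be bounded from above or regular in any direction. We prove local existence and uniqueness for data of any size, assuming $\rho_0\in L^{p_0}$ if $d=2$ and $\exp(K_0\log^2\rho_0)\in L^1$ if $d=3$, where $p_0$ and $K_0$ are finite absolute constants. The solution is global when the initial energy is small. The density becomes bounded instantly, and its discontinuities are carried by a unique bi-H\"older flow.

Both classes of densities lie beyond the reach of Yudovich's method. Uniqueness comes from a monotonicity formula: the time derivative of a critical Riesz potential of the pressure controls the square of the strain. The planar form of this formula is proved by integral geometry.
\end{abstract}

\maketitle

\section{Introduction and main results}

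This paper concerns the Cauchy problem for a viscous and heat-conducting ideal gas, in dimension two or three, when the initial density is a measurable function which may be both discontinuous and \emph{unbounded}.

\subsection{The system of equations}

We work on $\T^d=\R^d/(2\pi\mathbb Z)^d$, with $d\in\{2,3\}$. The density $\rho>0$, the velocity $u\in\R^d$ and the temperature $\theta>0$ obey the Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)=\dv\sigma,\\
&c_v\big(\partial_t(\rho\theta)+\dv(\rho\theta u)\big)-\kappa\Delta\theta=\sigma:\nabla u,
\end{aligned}\right.
\end{equation}
with initial datum $(\rho_0,u_0,\theta_0)$. The stress tensor and the pressure are
\[
\sigma=\tau(u)-P\,\Id,\qquad \tau(u)=\mu(\nabla u+{}^t\nabla u)+\lambda\dv u\,\Id,\qquad P=\rho\theta .
\]
The coefficients are constant, with $c_v,\kappa,\mu>0$ and $2\mu+3\lambda\ge0$. We write
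\[
\nu=2\mu+\lambda,\qquad \mc L=-\mu\Delta-(\lambda+\mu)\nabla\dv,\qquad \dot f=\partial_tf+u\cdot\nabla f .
\]

\subsection{Overview of the literature}

For smooth data, system \eqref{NSF} was solved locally in time by Nash \cite{Nash}, and globally near equilibrium by Matsumura and Nishida \cite{MN}. Danchin \cite{Dan} and Chikami and Danchin \cite{CD} reached critical Besov spaces, in which the density is still continuous. At the other end of the scale are the finite energy solutions of Lions \cite{Lions} and Feireisl \cite{Fe}. They exist under suitable constitutive laws, and their density is only integrable to some power. They coincide with a smooth solution when there is one \cite{FN}, but the theory gives no uniqueness for rough data; see \cite{NU} for recent non-uniqueness results.

Hoff \cite{H95,H97} introduced an intermediate class of solutions with bounded, discontinuous density, and constructed them globally in time for small energy. Huang and Li \cite{HL} extended the construction for \eqref{NSF} to large oscillations and vacuum. Neither \cite{H97} nor \cite{HL} proves that these weak solutions are unique.

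\subsection{Goal of the study}

Our starting point is the work of Fanelli and Mart\'inez-Martini \cite{FM}. They ask for a theory of heat-conducting flows with singular densities which provides uniqueness and describes how the singularities evolve. They build one, locally in time, for densities that are uniformly close to a constant and have striated regularity. Chen and Zhong \cite{CZ} have since obtained a global result for three-dimensional density patches of small energy, under compatibility conditions and again with striated regularity.

We show that, for the ideal gas, such a theory needs no smallness and no regularity of the density, and \emph{not even its boundedness}.

\subsection{The case of bounded densities}\label{ss:bounded}

More is known for barotropic flows. The transport of discontinuities was studied in \cite{H02,HS}. Uniqueness was proved for linear pressure laws in \cite{H06,DM}, and under striated regularity in \cite{DFP,LZo}. Very recently, Pescatore and Violini \cite{PV} for $d=2$, and Hong, Peng and Zhu \cite{HPZ} for $d=3$, proved it for nonlinear pressure laws and densities which are only bounded; see also \cite{SU}.

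Boundedness has a precise role in this circle of ideas. The rough part of the velocity is $\nu^{-1}\nabla\Delta^{-1}P$, so the pressure acts as the vorticity does in the planar Euler equations. A bounded pressure gives a log-Lipschitz velocity, and one concludes with Osgood's lemma, as Yudovich did. That argument tolerates $L^q$ norms which grow roughly like $\log q$, hence singularities like $\log\log(1/|x|)$, and little more \cite{Yud}. For the forced Euler equations, uniqueness is false when the vorticity is only in $L^p$, however large the finite exponent $p$ is \cite{Vis}. To our knowledge, no uniqueness theorem was available for multi-dimensional compressible Navier--Stokes equations with general initial densities beyond the Yudovich range.

\subsection{Main results}

We denote by $\|\cdot\|_q$ the norm of $L^q(\T^d)$, and we fix the auxiliary exponent $p_*=1000$. The initial data will satisfy $\rho_0,\theta_0>0$ and
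\begin{equation}\label{N0}
\mc N_0:=\|\rho_0\|_{p_*}+\|1/\rho_0\|_\infty+\|1/\theta_0\|_\infty+\|(u_0,\theta_0)\|_{W^{1,4}}<\infty .
\end{equation}

\begin{definition}\label{d:Hoff}
A \emph{Hoff solution} on $[0,T]$ is a distributional solution of the Cauchy problem for \eqref{NSF}, with $\rho,\theta>0$, such that:
\begin{itemize}
\item[(H1)] $\rho\in L^\infty_T(L^{p_*})$ and $1/\rho\in L^\infty_T(L^\infty)$;
\item[(H2)] $u,\theta$ are continuous on $[0,T]\times\T^d$, and $t^{1/20}\nabla(u,\theta)\in L^\infty_T(L^4)$;
\item[(H3)] $(\dot u,\dot\theta)$ and $t^{1/2}\nabla(\dot u,\dot\theta)$ belong to $L^2_T(L^2)$.
\end{itemize}
\end{definition}

\begin{thm}\label{th:main}
There are finite absolute constants $p_0\ge p_*$ and $K_0>0$ with the following property. Let the initial datum satisfy \eqref{N0} and
\begin{equation}\label{tail}
\rho_0\in L^{p_0}(\T^2)\quad\text{if }d=2,\qquad\qquad
\int_{\T^3}\exp\big(K_0\log^2\rho_0\big)\,dx<\infty\quad\text{if }d=3 .
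\end{equation}

\noindent\textsc{Existence.} There is a Hoff solution on $[0,T]$, where $T>0$ depends only on the coefficients and on a bound for $\mc N_0$. Its pressure is bounded at positive times: for some constant $C_*$,
\begin{equation}\label{Pbound}
\|P(t)\|_\infty\le\frac{\nu}{t}\,\big(1+C_*t^{1/35}\big).
\end{equation}

\noindent\textsc{Uniqueness.} On any time interval, there is at most one Hoff solution with this datum.

\smallskip
\noindent\textsc{Propagation of singularities.} Exactly one integral curve $\psi(\cdot,y)$ of $u$ starts from each $y\in\T^d$. The maps $\psi(t,\cdot)$ are bi-H\"older homeomorphisms of $\T^d$. There are continuous functions $\mf a,\mf b$ on $[0,T]\times\T^d$, positive for $t>0$, such that
\begin{equation}\label{repr}
\frac1{\rho(t,\psi(t,y))}=\frac{\mf a(t,y)}{\rho_0(y)}+\mf b(t,y)\qquad\text{for all }t\text{ and almost all }y .
\end{equation}
\end{thm}

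By \eqref{repr}, the essential discontinuities of the specific volume $1/\rho(t)$ are exactly the images under $\psi(t,\cdot)$ of those of $1/\rho_0$, whatever their geometry.

Our second result is global in time. It involves the relative energy
\[
E(t)=\int_{\T^d}\Big(\tfrac12\rho|u|^2+(\rho\log\rho-\rho+1)+c_v\rho(\theta-\log\theta-1)\Big)dx .
\]

\begin{thm}\label{th:global}
For every $B>0$ there is $\varepsilon>0$, depending only on $B$ and the coefficients, such that the solution of Theorem \ref{th:main} is global whenever $\mc N_0\le B$ and $E(0)\le\varepsilon$. Moreover, $\rho$ and $1/\rho$ are bounded on $[1,\infty)\times\T^d$, and the jumps of $1/\rho$ decay exponentially: $\mf a(t,y)\le C_*e^{-t/(2\nu)}$.
\end{thm}

\begin{rmk}
When $d=2$, the density may have singularities $|x-x_0|^{-s}$ with $s<2/p_0$. When $d=3$, it may be any function of BMO which is bounded below by a positive constant, or blow up like $\exp(c\sqrt{\log(1/|x|)})$ with $K_0c^2<3$; its $L^q$ norms may grow exponentially in $q$. In both cases it may be unbounded on every open set. No compatibility condition is imposed.
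\end{rmk}

\begin{rmk}
For bounded densities, Theorem \ref{th:main} already dispenses with the smallness and the striated regularity assumed in \cite{FM}. It does not contain the results of \cite{FM} or \cite{CZ}, which are set in the whole space and propagate tangential regularity, and which allow for more general pressure laws and for vacuum, respectively.
\end{rmk}

\begin{rmk}
We have not optimised $p_0$. The scaling $(\rho,u,\theta)\mapsto(R\rho,u,\theta)(Rt,Rx)$ of \eqref{NSF} points to $L^d$ as the critical space for the density. We do not decide whether uniqueness holds in dimension three for $\rho_0\in L^p$.
\end{rmk}

\subsection{Strategy of the proof}

At small scales the temperature is nearly constant, and $\rho$ behaves like a solution of the vortex density equation $\partial_t\rho+\dv(\rho\nabla\Delta^{-1}\rho)=0$. Inequality \eqref{Pbound} is the counterpart of the bound $\rho\le1/t$ for that equation \cite{LZ,SV}. By \eqref{repr}, the rate $1/t$ is attained whenever $\rho_0$ is unbounded. It is not integrable, and Osgood's lemma does not apply.

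The way out is that a large strain cannot last. Let $\phi\approx tP/\nu$, which takes its values in $[0,1]$, and consider
\[
I_j(t,x)\approx\int_{2^{-j}<|y-x|<1}\frac{\phi(t,y)}{|y-x|^d}\,dy,\qquad 0\le I_j\le Cj .
\]
Let $S_ju$ be the velocity smoothed at the scale $2^{-j}$. We prove that
\[
(\partial_t+S_ju\cdot\nabla)I_j\ \ge\ c\,t\,|\nabla S_ju|^2-\text{errors}.
\]
So the stretching accumulated by a particle between the times $t$ and $2t$ is of order $\sqrt j$, whereas the log-Lipschitz bound gives $j$. In dimension three the errors have size $j/t$. In dimension two the term of that size turns out to have a favourable sign, which we detect by integrating over all the lines of the plane. This accounts for the difference between the two assumptions in \eqref{tail}.

To pass from single particles to solutions, we use $e^{-I_j/\Lambda}$, with $\Lambda$ large, as a weight on the $j$-th dyadic block of $\xi=\nabla\Delta^{-1}(\rho_2-\rho_1)$. The resulting estimate is coupled with an energy estimate for the velocity and the temperature. Two solutions with the same datum agree to a high order as $t\to0$, and an iteration improves this order indefinitely.

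Several ingredients come from earlier work. The effective velocity and the time-weighted estimates follow \cite{H95,H97,Has,DFP,FM}. Densities are compared in a negative Sobolev norm in \cite{H06,DM,PV}. The tensor $\mc T$ of Subsection \ref{ss:weighted} is the stress-energy tensor of Coulomb flows \cite{Ser}. Expanding the velocity around a point into a scale-dependent linear field is a device from the study of the Euler equations \cite{KS,EJ}. The potential $I_j$ is a truncated version of the one defining the exponential transform \cite{GP}. The use of weights is in the spirit of the losing estimates of \cite{BC}, and of \cite{Ali,BJ}.

\subsection*{Outline of the paper}
Section \ref{s:tools} contains the analytic tools, among them the inequality behind the monotonicity formula. Sections \ref{s:apriori} and \ref{s:exist} deal with a priori estimates and existence. Uniqueness and \eqref{Pbound} are proved in Section \ref{s:uniq}. Section \ref{s:flow} treats the flow and Theorem \ref{th:global}. A one-dimensional inequality is proved in Appendix \ref{app}.

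\section{Analytic toolbox}\label{s:tools}

\subsection{Notation and Littlewood--Paley theory}

We use two kinds of constants. The letters $C,c$ denote positive \emph{absolute} constants, which do not depend on $p_0$ or $K_0$. The constants $C_*,c_*$, and those hidden in $\lesssim$ and $O_*(\cdot)$, may depend on the coefficients and on the norms of the data and solutions at hand. The symbol $O(\cdot)$ hides an absolute constant.

A planar solution is also a solution on $\T^3$ which is independent of $x_3$. We therefore use the three-dimensional Sobolev and Gagliardo--Nirenberg inequalities throughout, in particular $W^{1,4}\subset C^{1/4}$ and
\begin{gather}
\|f\|_\infty\le C\|f\|_2^{1/7}\|f\|_{W^{1,4}}^{6/7},\quad
\|\nabla f\|_\infty\le C\|f\|_\infty^{1/5}\|f\|_{W^{2,4}}^{4/5},\quad
\|\nabla f\|_8^2\le C\|f\|_\infty\|f\|_{W^{2,4}},\label{GN}\\
t^{-1/10}\|f\|_4^2\le\delta\|f\|_{H^1}^2+C\delta^{-3}\,t^{-2/5}\|f\|_2^2\qquad(\delta>0).\label{GN4}
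\end{gather}
The operator $\Delta^{-1}$ vanishes on constants, and $\Q=\nabla\Delta^{-1}\dv$. Recall that $\|\nabla^2\Delta^{-1}f\|_q\le Cq\|f\|_q$ for $2\le q<\infty$. If $(\rho,u)$ solves the mass equation, the operator $\mathsf Df=\partial_tf+\dv(fu)$ satisfies
\begin{equation}\label{comm}
\mathsf D(\rho f)=\rho\dot f,\qquad \mathsf D\partial_if=\partial_i\mathsf Df-\dv(f\partial_iu),\qquad \mathsf D\partial_if=\partial_i\dot f+O(|\nabla u||\nabla f|).
\end{equation}

Functions on $\T^d$ are viewed as periodic functions, and convolutions are taken over $\R^d$. Fix a smooth, radial, non-increasing function $\chi$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. For real $j$, set $S_j=\chi(2^{-j}D)$ and $\Delta_j=S_j-S_{j-1}$. The spectrum of $\Delta_jf$ lies in the annulus of radii $2^{j-1}$ and $2^{j+1}$, and $f=\sum_{j\in\mathbb N}\Delta_jf$ when $f$ has zero mean. The kernels of $S_j$, $\Delta_j$, $\Delta_j\Q$, $2^{-j}\Delta_j\Q\dv$ and $2^j\Delta_j\nabla\Delta^{-1}$ are $L^1$-dilates of fixed Schwartz functions \cite{BCD}. Even after multiplication by $(1+2^j|y|)^2$, they are bounded by $C\Phi_j$, where
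\[
\Phi_j(y)=2^{jd}(1+2^j|y|)^{-d-3}.
\]

\subsection{Parabolic smoothing with an unbounded density}

The next lemma replaces maximal regularity. It combines Hoff's energy estimates with the exponential weights of Davies \cite{Dav}.

\begin{lemma}\label{l:parab}
Let $T\le1$, and let $(\rho,u)$ be a smooth solution of the mass equation on $[0,T]\times\T^3$, with $\rho>0$. Let $\mc A$ be $\mc L$ or $-(\kappa/c_v)\Delta$, and let $z$ be a smooth solution of $\rho\dot z+\mc Az=\rho f$, $z(0)=z_0$. Then
\begin{align}
\|\sqrt\rho\,\dot z\|_{L^2_T(L^2)}&\lesssim\|\nabla z_0\|_2+\|\sqrt\rho f\|_{L^2_T(L^2)},\label{par1}\\
\|\nabla z(t)\|_4&\lesssim t^{-1/40}\|z_0\|_{W^{1,4}}+\int_0^t(t-s)^{-9/10}\|\sqrt\rho f(s)\|_2\,ds.\label{par2}
\end{align}
The constants depend only on the coefficients and on bounds for $1/\rho$ and $u$ in $L^\infty$, for $\rho$ in $L^\infty_T(L^{p_*})$ and for $\nabla u$ in $L^2_T(L^4)$.
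\end{lemma}

\begin{proof}
Put $X_0=\int\rho|z|^2$, $X_1=\int\mc Az\cdot z\approx\|\nabla z\|_2^2$, $X_2=\int\rho|\dot z|^2$ and $h=1+\|\nabla u\|_4^2\in L^1(0,T)$. Define $m$ by $1/m=1/2+1/(2p_*)$, and let $a=3/(4-6/p_*)<0.752$. Elliptic regularity and interpolation give
\begin{equation}\label{ell}
\|\nabla^2z\|_m\lesssim\|\sqrt\rho(f-\dot z)\|_2,\qquad\|\nabla z\|_4\lesssim\|\nabla z\|_2^{1-a}\|\nabla^2z\|_m^{a}.
\end{equation}
Test the equation with $\dot z$. The convection term produces $\int|\nabla u||\nabla z|^2\le\|\nabla u\|_4\|\nabla z\|_2\|\nabla z\|_4$. By \eqref{ell} we get $X_1'+X_2\lesssim hX_1+\|\sqrt\rho f\|_2^2$, which proves \eqref{par1}.

Suppose now that $f=0$, and let $U(t,s)$ be the propagator of the equation. We have $X_0'+2X_1=0$. By \eqref{comm}, $\rho\ddot z+\mc A\dot z=\dv O_*(|\nabla u||\nabla z|)$, so that $X_2'\lesssim h\|\nabla z\|_4^2\lesssim h(X_1+X_2)$. Multiplying the inequalities for $X_1$ and $X_2$ by $t-s$ and $(t-s)^2$, we find
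\[
(t-s)X_1(t)+(t-s)^2X_2(t)\lesssim X_0(s).
\]
Hence, by \eqref{ell},
\begin{equation}\label{smooth}
(t-s)\|\nabla^2U(t,s)g\|_m+(t-s)^{0.876}\|\nabla U(t,s)g\|_4\lesssim\|\sqrt{\rho(s)}\,g\|_2 .
\end{equation}
By Duhamel's formula, this accounts for the integral in \eqref{par2}.

It remains to estimate $U(t,0)z_0$. Cover $\T^3$ by $O(R^{-3})$ balls $B_i$ of radius $R=t^{0.49}$ and centre $x_i$, so that the balls $3B_i$ have bounded overlap. Write $z_0=z_0(x_i)+f_i+g_i$, with $f_i$ supported in $3B_i$ and $g_i$ outside $3B_i$. Constants are solutions of the equation. By the inequalities of H\"older and Morrey, $\|\sqrt{\rho(0)}f_i\|_2\lesssim R^{1.748}\|\nabla z_0\|_{L^4(3B_i)}$. So \eqref{smooth} yields
\[
\|\nabla U(t,0)f_i\|_4\lesssim t^{-1/40}\|\nabla z_0\|_{L^4(3B_i)} .
\]
For $y(s)=U(s,0)g_i$, we use the weight $\varphi=t^{-1/2}\operatorname{dist}(\cdot,\T^3\setminus3B_i)$. Since $\lambda+\mu\ge0$, testing with $e^{2\varphi}y$ gives
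\[
\frac d{ds}\int\rho e^{2\varphi}|y|^2\lesssim\int\big(\rho|u||\nabla\varphi|+|\nabla\varphi|^2\big)e^{2\varphi}|y|^2\lesssim\frac1t\int\rho e^{2\varphi}|y|^2 .
\]
Therefore $\|y(t)\|_{L^2(B_i)}\lesssim\exp(-t^{-0.01})\|z_0\|_\infty$. Interpolating on $B_i$ with the bound on $\nabla^2y$ in \eqref{smooth}, we get $\|\nabla y(t)\|_{L^4(B_i)}\lesssim t\|z_0\|_\infty$. Summing the fourth powers of the $L^4(B_i)$ norms over $i$ completes the proof.
\end{proof}

\subsection{An inequality for the Newtonian field}

Let $s_d$ be the area of the unit sphere of $\R^d$, and let
\[
\mc K(y)=\frac y{s_d|y|^d},\qquad\text{so that}\qquad\nabla\mc K(y)=\frac1{s_d|y|^d}\Big(\Id-d\,\frac{y\otimes y}{|y|^2}\Big)\quad(y\ne0).
\]
Given a measurable $\phi:\R^d\to[0,1]$ and $0<r\le1$, we set $\mc O=\{r<|y|<1\}$ and
\[
V=\mc K*(\phi\one_{\mc O}),\qquad\Sigma(s)=\int_{s<|y|<1}\nabla\mc K(y)\,\phi(y)\,dy\quad(r\le s\le1).
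\]
Splitting the convolution at the radius $2|y|$ and using Taylor's formula outside, we see that
\begin{equation}\label{Vexp}
V(y)-V(0)=\Sigma\big(\max\{|y|,r\}\big)\,y+O(|y|)\qquad\text{for }|y|\le1 .
\end{equation}

\begin{prop}\label{p:newton}
With $|\cdot|$ denoting the Hilbert--Schmidt norm,
\[
\mc P:=\frac d{s_d}\int_{\mc O}\big(1-\phi(y)\big)\frac{y\cdot(V(y)-V(0))}{|y|^{d+2}}\,dy\ \ge\ \frac12|\Sigma(r)|^2-C-C(d-2)\log\frac1r .
\]
\end{prop}

\begin{proof}
\emph{The case $d=3$.} The matrices $\Sigma(s)$ are traceless, and $\nabla\mc K$ has zero mean on spheres. By \eqref{Vexp}, up to an error $O(\log\frac1r)$, the quantity $\mc P$ equals
\[
-\int_{\mc O}(1-\phi)\nabla\mc K:\Sigma(|y|)\,dy=\int_{\mc O}\phi\,\nabla\mc K:\Sigma(|y|)\,dy=-\int_r^1\Sigma'(s):\Sigma(s)\,ds=\frac12|\Sigma(r)|^2 .
\]

\emph{The case $d=2$.} Here we cannot afford the logarithm, and we compute exactly. We have
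\[
\mc P=\iint_{\mc O\times\mc O}H(x,y)\big(1-\phi(x)\big)\phi(y)\,dx\,dy,\qquad H(x,y)=\frac{x\cdot\big(\mc K(x-y)+\mc K(y)\big)}{\pi|x|^4}.
\]
For $y\in\mc O$, Gauss's theorem gives
\[
\int_{\mc O}H(x,y)\,dx=\frac{1-|y|^2}{2\pi|y|^2},\qquad\int_{\mc O}H(y,x)\,dx=\frac{1-r^2/|y|^2}{2\pi|y|^2}.
\]
The difference of these two functions has norm at most $1$ in $L^1(\mc O)$. The antisymmetric part of $H$ annihilates $\phi(x)\phi(y)$, so its contribution to $\mc P$ is $O(1)$.

To compute the symmetric part, let $\gamma,\gamma_x,\gamma_y$ be the angles of the triangle $0,x,y$ at these three vertices. By the law of sines,
\[
2\pi^2|x|^2|y|^2H(x,y)=\frac{|y|^2\cos\gamma_x}{|x||x-y|}+\frac{|y|\cos\gamma}{|x|}
=\frac{\sin\gamma_x\cos(\gamma_x-\gamma)}{\sin\gamma}
=\frac{\sin\gamma_x\cos\gamma_y+\cos\gamma\sin2\gamma_x}{\sin\gamma}.
\]
Adding the same expression with $x$ and $y$ exchanged gives
\[
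1+2\cos\gamma\cos(\gamma_x-\gamma_y)=-\cos2\gamma+4\sin\gamma_x\sin\gamma_y\cos\gamma .
\]
Thus
\[
\frac{H(x,y)+H(y,x)}2=-\frac12\nabla\mc K(x):\nabla\mc K(y)+\frac1{\pi^2}G(x,y),\qquad G=\frac{\sin\gamma_x\sin\gamma_y\cos\gamma}{|x|^2|y|^2}.
\]
The first term contributes exactly $\frac12|\Sigma(r)|^2$ to $\mc P$. Since $\sin\gamma_x\sin\gamma_y\le\min\{|x|/|y|,|y|/|x|\}$, the kernel $G$ is integrable on $\R^2\times\mc O$, and the integral of $|G|$ over $(\R^2\setminus\mc O)\times\mc O$ is $O(1)$. With $f=\phi\one_{\mc O}$, it is therefore enough to prove that
\begin{equation}\label{Gpos}
\iint_{\R^2\times\R^2}G(x,y)\big(1-f(x)\big)f(y)\,dx\,dy\ge0 .
\end{equation}

The kernel $G$ changes sign, but we claim that each line contributes a non-negative amount. We use the formula $dx\,dy=|x-y|\,ds\,ds'\,d\mf l$ of integral geometry \cite{San}, where $d\mf l$ is the invariant measure on lines and $s,s'$ are the arclength coordinates of $x,y$ on $\mf l$. Let $\mf l$ be at distance $\delta>0$ from the origin. Parametrise its points by their polar angle $\varphi\in(0,\pi)$, measured from the direction of $\mf l$. Then
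\[
\sin\gamma_x=\sin\varphi=\frac\delta{|x|},\qquad ds=\frac{|x|^2}\delta\,d\varphi,\qquad\gamma=|\varphi-\varphi'|,\qquad|x-y|=\frac{|x||y|\sin\gamma}\delta .
\]
Consequently
\[
G\,dx\,dy=\frac1{2\delta}\sin\big(2|\varphi-\varphi'|\big)\,d\varphi\,d\varphi'\,d\mf l,
\]
and \eqref{Gpos} follows from Lemma \ref{l:line}.
\end{proof}

\section{A priori estimates}\label{s:apriori}

\subsection{Reformulation and main statement}

We introduce
\[
\vt=\frac\theta\nu,\qquad v=\nabla\Delta^{-1}(\rho\vt),\qquad w=u-v,\qquad F=\dv u-\rho\vt=\dv w-\langle\rho\vt\rangle,
\]
where $\langle\cdot\rangle$ is the mean over $\T^d$. Thus $w$ is the effective velocity and $\nu F$ is the effective viscous flux. Since $\mc Lv=-\nabla P$, the momentum equation reads
\begin{equation}\label{weq}
\mc Lw=-\rho\dot u,\qquad\text{that is,}\qquad\rho\dot w+\mc Lw=-\rho\dot v .
\end{equation}
The temperature equation is an equation for $P$, and it gives
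\begin{equation}\label{vdot}
\dot v=u\cdot\nabla v-\Q(\rho\vt u)+(\nu c_v)^{-1}\big(\kappa\nabla\theta+\nabla\Delta^{-1}(\sigma:\nabla u)\big).
\end{equation}

\begin{prop}\label{p:apriori}
For every $B>0$ there are $T=T(B)\in(0,1]$ and $C_*$, depending only on $B$ and the coefficients, with the following property. For any smooth solution on $[0,T']$, $T'\le T$, with $\mc N_0\le B$, we have $\theta\ge1/(2B)$, and all the norms in \textup{(H1)--(H3)} are at most $C_*$, as is $\sup_tt^{1/2}\|(\dot u,\dot\theta)(t)\|_2$.
\end{prop}

The proof is given in Subsection \ref{ss:close}. We first establish two lemmas which hold for every Hoff solution with $\mc N_0<\infty$.

\subsection{Static estimates}

Set $\alpha=1/35$ and
\[
k_0(t)=t^{-1/2}+\|(\dot u,\dot\theta)(t)\|_{H^1},\qquad\text{so that}\qquad\int_0^Tt\,k_0^2\,dt<\infty .
\]

\begin{lemma}\label{l:static}
We have
\begin{gather}
\|(u,\theta)(t)-(u_0,\theta_0)\|_\infty\lesssim t^\alpha,\qquad\|(u,\theta)(t)\|_{C^\alpha}\lesssim1,\label{holder}\\
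\|(w,\theta)(t)\|_{W^{2,4}}\lesssim k_0(t),\qquad\int_0^t\big(k_0^{4/5}+\|\nabla w\|_\infty+\|F\|_\infty\big)\,ds\lesssim t^{1/5}.\label{W24}
\end{gather}
The constants depend only on the coefficients, on $\max\{T,1\}$, on $\mc N_0$ and on the norms in \textup{(H1)--(H3)}.
\end{lemma}

\begin{proof}
Let $z=(u,\theta)$. Since $\partial_tz\in L^2_T(L^2)$, we have $\|z(t)-z(s)\|_2\lesssim|t-s|^{1/2}$. By \eqref{GN} and (H2), $\|z(t)-z(t/2)\|_\infty\lesssim t^{1/14-3/70}=t^\alpha$. Summing over dyadic times gives the first bound in \eqref{holder}. The second follows from
\[
|z(t,x)-z(t,y)|\lesssim\min\big\{t^{-1/20}|x-y|^{1/4},\ t^\alpha+|x-y|^{1/4}\big\}.
\]

The field $v$ is bounded in $W^{1,p_*}$, so $w$ is bounded. By \eqref{weq}, $\|w\|_{W^{2,4}}\lesssim1+\|\rho\|_{12}\|\dot u\|_6\lesssim k_0$. Then \eqref{GN} gives $\|\nabla w\|_\infty\lesssim k_0^{4/5}$ and $\|\sigma:\nabla u\|_4\lesssim1+\|\nabla w\|_8^2\lesssim k_0$. The temperature equation now shows that $\|\theta\|_{W^{2,4}}\lesssim k_0$. Finally,
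\[
\int_0^tk_0^{4/5}\,ds\le\Big(\int_0^tsk_0^2\,ds\Big)^{2/5}\Big(\int_0^ts^{-2/3}\,ds\Big)^{3/5}\lesssim t^{1/5}.\qedhere
\]
\end{proof}

\subsection{Estimates for the density}

The renormalisation theorem of DiPerna and Lions \cite{DL} applies to Hoff solutions, because $\rho\in L^\infty_T(L^2)$ and $u\in L^2_T(H^1)$. In particular,
\begin{equation}\label{vol}
(\partial_t+u\cdot\nabla)\frac1\rho=\vt+\frac F\rho .
\end{equation}

\begin{lemma}\label{l:rho}
Let $G_0(t)=\int_0^t\|F\|_\infty\,ds$. For all $1\le q\le\infty$,
\[
\|\rho(t)\|_q\le e^{G_0(t)}\|\rho_0\|_q,\qquad\|1/\rho(t)\|_\infty\le e^{G_0(t)}\big(\|1/\rho_0\|_\infty+t\sup\vt\big).
\]
\end{lemma}

\begin{proof}
Let $b(\rho)$ equal $\rho^q$ up to some level, and continue it by its tangent beyond that level. Then $0\le\rho b'-b\le(q-1)b$. As $\dv u\ge-\|F\|_\infty$, we get $\frac d{dt}\int b(\rho)\le q\|F\|_\infty\int b(\rho)$. Letting the level, and then $q$, tend to infinity proves the first bound. The second is the maximum principle for \eqref{vol}.
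\end{proof}

\subsection{Closing the bootstrap argument}\label{ss:close}

\begin{proof}[Proof of Proposition \ref{p:apriori}]
Consider the largest interval $[0,T'']$ on which
\begin{equation}\label{boot}
\int_0^t\|F\|_\infty\,ds\le1,\qquad\|(u,\theta)-(u_0,\theta_0)\|_\infty\le\frac1{2B},\qquad t^{1/20}\|\nabla(u,\theta)\|_4\le1 .
\end{equation}
On this interval, all the constants below depend only on $B$ and the coefficients. Lemma \ref{l:rho} bounds the norms in (H1). The function $Q=\rho+|\nabla u|+|\nabla\theta|$ satisfies $\|Q\|_4\lesssim t^{-1/20}$. Hence $\|\sigma:\nabla u\|_2\lesssim t^{-1/10}$, and $\|\dot v\|_4\lesssim t^{-1/10}$ by \eqref{vdot}. Applying Lemma \ref{l:parab} to $w$ and to $\theta$, we obtain
\begin{equation}\label{level1}
\|\nabla(u,\theta)(t)\|_4\lesssim t^{-1/40},\qquad\int_0^{T''}Z\,dt\lesssim1,\qquad\text{where }Z=\int\rho\big(|\dot u|^2+c_v|\dot\theta|^2\big).
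\end{equation}

Next we apply $\mathsf D$ to the last two equations of \eqref{NSF}. By \eqref{comm}, $\mathsf D\sigma=\tau(\dot u)-\rho\dot\theta\,\Id+O_*(|\nabla u|^2)$, and
\begin{align*}
\rho\ddot u+\mc L\dot u&=\dv O_*\big(Q^2+\rho|\dot\theta|\big),\\
c_v\rho\ddot\theta-\kappa\Delta\dot\theta&=\dv O_*(Q^2)+O_*\big(Q(|\nabla\dot u|+Q^2+\rho|\dot\theta|)\big).
\end{align*}
Testing with $\dot u$ and $\dot\theta$, and using Young's inequality, we find
\[
Z'+c_*\|(\dot u,\dot\theta)\|_{H^1}^2\lesssim Z+t^{-1/5}+t^{-1/10}\|\dot\theta\|_4^2 .
\]
By \eqref{GN4}, the right-hand side may be replaced with $t^{-2/5}(1+Z)$. We multiply by $t$ and use \eqref{level1} and Gr\"onwall's lemma. This bounds $\sup tZ$ and the norms in (H3).

By \eqref{level1} and Lemma \ref{l:static}, the three left-hand sides in \eqref{boot} are at most $C_*t^{1/40}$. If $T$ is small, the inequalities in \eqref{boot} are strict, and therefore $T''=T'$.
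\end{proof}

\section{Proof of existence}\label{s:exist}

Let $\mc N_0\le B$. We mollify the datum with a non-negative kernel, which preserves this bound. Each regularised datum generates a smooth solution on a maximal interval $[0,T_n)$.

We claim that $T_n>T(B)$. If not, Proposition \ref{p:apriori} holds up to $T_n$, and $\rho$ is bounded by Lemma \ref{l:rho}. Differentiate the mass equation, and use $\dv u=F+\rho\vt$ together with the logarithmic estimate for $\nabla v$ in $L^\infty$. On $[T_n/2,T_n)$ this gives, with constants depending on $n$,
\[
\frac d{dt}\|\nabla\rho\|_4\lesssim(1+\|\nabla u\|_\infty)\|\nabla\rho\|_4+k_0,\qquad\|\nabla u\|_\infty\lesssim k_0+\log(e+\|\nabla\rho\|_4).
\]
So $\rho$ stays bounded in $W^{1,4}$, and $\nabla u\in L^2_{T_n}(L^\infty)$. By elliptic regularity, $(u,\theta)$ stays bounded in $H^2$. These norms, together with the lower bounds for $\rho$ and $\theta$, control the lifespan of a strong solution (see \cite{CK}, and \cite{FL} for the periodic setting), and higher regularity persists as long as that solution exists. This contradicts the maximality of $T_n$.

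The solutions $(\rho^n,u^n,\theta^n)$ thus satisfy (H1)--(H3) and \eqref{holder} uniformly on $[0,T(B)]$. Along a subsequence, $(u^n,\theta^n)$ converges uniformly, $\rho^n(t)$ converges weakly in $L^{p_*}$ for every $t$, and $\nabla(u^n,\theta^n)$ and $(\dot u^n,\dot\theta^n)$ converge weakly in $L^2_T(L^2)$. Every term of \eqref{NSF}, except the heating, is linear in the weakly convergent quantities. For the heating we write
\[
\sigma^n:\nabla u^n=\dv(\sigma^nu^n)-u^n\cdot\dv\sigma^n,
\]
and note that $\dv\sigma^n=\rho^n\dot u^n$ is bounded in $L^2_T(L^{3/2})$. Hence the limit is a Hoff solution, and it obeys the bounds of Proposition \ref{p:apriori}.

Smooth solutions satisfy $E'=-\int\big(\theta^{-1}\tau(u):\nabla u+\kappa\theta^{-2}|\nabla\theta|^2\big)\le0$. By convexity in $\rho$, the limit satisfies
\begin{equation}\label{Edec}
E(t)\le E(0).
\end{equation}
The bound \eqref{Pbound} will follow from Lemma \ref{l:phi}.

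\section{Uniqueness}\label{s:uniq}

In this section we work on an interval $(0,T_1]$. The time $T_1$ depends on the solutions under consideration, and it will be reduced finitely many times. We assume \eqref{tail}, and we choose $p_0$ and $K_0$ at the end.

\subsection{The monotonicity formula}

Let $(\rho,u,\theta)$ be a Hoff solution. We first normalise its pressure.

\begin{lemma}\label{l:phi}
On $(0,T_1]\times\T^d$ one can write $\rho\vt=\beta\phi$, where $0\le\phi\le1$ and
\begin{gather}
|t\beta-1|\le C_*t^\alpha\le\tfrac12,\qquad t|\beta(t,x)-\beta(t,y)|\le|x-y|^{\alpha/2},\label{beta}\\
|F|+|\mathsf D(1-\phi)|\le g(t),\qquad\int_0^{T_1}g\,dt\le1.\label{meq}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bar\vt(t)$ be the mollification of $\theta_0/\nu$ at the scale $t$. By \eqref{holder},
\[
|\bar\vt-\vt|+t|(\partial_t+u\cdot\nabla)\bar\vt|\lesssim t^\alpha .
\]
Put $g_0=t^{\alpha-1}+\|F\|_\infty$ and $G_1=\int_0^tg_0\lesssim t^\alpha$. For a large constant $M$, define
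\[
\Theta=t\,\bar\vt\,e^{-MG_1},\qquad\phi=\rho\Theta,\qquad\beta=\vt/\Theta .
\]
With constants independent of $M$, we have
\[
-C_*(1+M)t^\alpha\le\dot\Theta-\vt+Mg_0\Theta\le C_*t^\alpha,
\]
and $g_0\Theta\ge c_*t^\alpha$ as long as $MG_1\le1$. Fixing $M$ large and then $T_1$ small, we get $g_0\Theta\le\vt-\dot\Theta\lesssim g_0\Theta$. Since $\mathsf D(1-\phi)=\dv u-\rho\dot\Theta=F+\rho(\vt-\dot\Theta)$, it follows that
\[
-g_0(1-\phi)\le\mathsf D(1-\phi)\le g_0+C_*g_0\phi .
\]
By renormalisation, the left inequality implies that $\int(\phi-1)_+$ is non-increasing. This integral vanishes at $t=0$, so $\phi\le1$. Then \eqref{meq} holds with $g=C_*g_0$.

Finally, $|t\beta-1|\lesssim t^\alpha$, and $t\beta$ is bounded in $C^\alpha$. Hence $t|\beta(t,x)-\beta(t,y)|\lesssim t^{\alpha/2}|x-y|^{\alpha/2}$, which gives \eqref{beta}.
\end{proof}

This proves \eqref{Pbound} for $t\le T_1$. For later times, apply Lemma \ref{l:rho} from the time $T_1$.

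We now collect the non-absolute constants in two functions of time:
\begin{equation}\label{kl}
k=\frac1t+C_*k_0,\qquad\ell=tk^2+h .
\end{equation}
Here $C_*$ is large enough for each bound of the form $\lesssim k_0$ used below to become $\le k$. The function $h\ge0$ is integrable. It is given by Proposition \ref{p:energy} when two solutions are compared, and is zero otherwise. We have $\ell\ge k\ge1/t$, and for small $T_1$,
\begin{equation}\label{intl}
\int_{t_0}^{t_1}\ell\,dt\le2\log\frac{t_1}{t_0}+1\qquad(0<t_0<t_1\le T_1).
\end{equation}
Since $|\dv v|\le C/t$ and $\|w\|_{C^{1,1/4}}\le k$, we have $\|\nabla\Delta_ju\|_\infty\le Ck$. Set $A_j=|\nabla S_ju|$. For $j,l\ge0$ it follows that
\begin{equation}\label{zyg}
\begin{gathered}
\|u-S_ju\|_\infty\le Ck2^{-j},\qquad\|\nabla^2S_ju\|_\infty\le Ck2^j,\qquad\|A_j\|_\infty\le Ck(1+j),\\
A_j(x)\le A_l(y)+Ck\big(1+|j-l|+2^j|x-y|\big).
\end{gathered}
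\end{equation}

For real $j\ge0$, define
\[
I_j=R_j*\phi,\qquad R_j(y)=\frac{\chi(2y)-\chi(2^{j+1}y)}{s_d|y|^d}.
\]
Because $0\le\phi\le1$, we have
\begin{equation}\label{Iprop}
I_0=0,\qquad0\le\frac{\partial I_j}{\partial j}\le C,\qquad|\nabla I_j|\le C2^j,\qquad|I_j(x)-I_j(y)|\le C\log(2+2^j|x-y|).
\end{equation}
The last bound is obtained by comparing $I_j$ with $I_l$, where $l\in[0,j]$ is the number closest to $\log_2(1/|x-y|)$. Finally, let
\[
g_2=g,\qquad g_3=g+1/t .
\]

\begin{prop}[Monotonicity formula]\label{p:mono}
For almost all $t\le T_1$ and all $j\ge0$, at every point,
\[
(\partial_t+S_ju\cdot\nabla)I_j\ \ge\ c\,tA_j^2-C\ell-Cj\,g_d .
\]
\end{prop}

\begin{proof}
We argue at the point $x=0$. Put $r=2^{-j}$ and $\beta_0=\beta(t,0)$, and let $\mc O,V,\Sigma,\mc P$ be associated with $\phi(t)$ as in Proposition \ref{p:newton}. Since $I_j=\int R_j-R_j*(1-\phi)$ and $\int R_j\le Cj$, the bound \eqref{meq} gives
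\begin{equation}\label{DI}
(\partial_t+S_ju\cdot\nabla)I_j(0)=-\int(1-\phi(y))\,\nabla R_j(y)\cdot\big(u(y)-S_ju(0)\big)\,dy+O(jg).
\end{equation}

\emph{Step 1: expansion of the velocity.} Let $B_s$ be the ball of radius $s$ centred at $0$. We decompose
\[
u=\beta_0V+w+\big[v-\mc K*(\rho\vt\one_{B_1})\big]+\mc K*\big((\beta-\beta_0)\phi\one_{B_1}\big)+\beta_0\,\mc K*(\phi\one_{B_r}).
\]
The field $w$ has norm at most $k$ in $C^{1,1/4}$. The bracket is bounded by $C/t$. In $B_1$ it is curl-free with constant divergence $-\langle\rho\vt\rangle$, hence harmonic. By \eqref{beta}, the source in the fourth term is at most $|y|^{\alpha/2}/t$. Splitting the convolution at the radius $2|y|$ shows that this term is an affine field, with a traceless matrix of size $O(1/t)$, plus $O(|y|^{1+\alpha/2}/t)$. The last term is $O(r/t)$. Together with \eqref{zyg}, this yields, for all $y\in\R^d$,
\begin{equation}\label{uexp}
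u(y)-S_ju(0)=\beta_0\big(V(y)-V(0)\big)+My+O\big(k(r+|y|^{1+\alpha/2})\big),
\end{equation}
where the matrix $M$ satisfies $|M|\le Ck$ and $\operatorname{tr}M=F(t,0)$.

By \eqref{Vexp}, $V(y)-V(0)=\Sigma(r)y+O(|y|\log(2+|y|/r))$ on $\R^d$. Integrating \eqref{uexp} against the kernel of $\nabla S_j$, we find
\begin{equation}\label{ASigma}
A_j(0)\le\beta_0|\Sigma(r)|+Ck .
\end{equation}

\emph{Step 2: evaluation of \eqref{DI}.} We have
\[
-\nabla R_j=\frac d{s_d}\frac y{|y|^{d+2}}\one_{\mc O}+O\big(r^{-d-1}\one_{B_r}+\one_{B_1\setminus B_{1/2}}\big).
\]
By \eqref{uexp}, the error term here contributes $O(\beta_0|\Sigma(r)|+k)$ to \eqref{DI}. In the main term we insert \eqref{uexp}. The field $V$ gives $\beta_0\mc P$, and the remainder gives $O(k)$. The linear field gives
\[
\operatorname{tr}M\int_{\mc O}\frac{1-\phi}{s_d|y|^d}\,dy+M:\Sigma(r)=O\big(jg+k|\Sigma(r)|\big).
\]
By Proposition \ref{p:newton}, the left-hand side of \eqref{DI} is therefore at least
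\[
\tfrac12\beta_0|\Sigma(r)|^2-Ck|\Sigma(r)|-Ck-Cjg_d\ \ge\ \tfrac14\beta_0|\Sigma(r)|^2-Ctk^2-Cjg_d .
\]
We conclude by \eqref{ASigma}, since $1/2\le t\beta_0\le2$.
\end{proof}

\subsection{Energy estimate for the difference of two solutions}

Let $(\rho_i,u_i,\theta_i)$, $i=1,2$, be Hoff solutions with the same datum, and write $\delta f=f_2-f_1$. From now on $k_0$ is the sum of the functions $k_0$ of the two solutions, while $\vt$, $A_j$ and $I_j$ refer to the first solution. Our unknowns are
\[
\xi=\nabla\Delta^{-1}\delta\rho,\qquad z=\delta u-\vt\xi,\qquad\eta=\delta\theta .
\]
The total masses agree, so $\dv\xi=\delta\rho$. The field $\xi$ is bounded in $W^{1,p_*}$, and it solves
\begin{equation}\label{xieq}
\partial_t\xi+\Q(\rho_2u_2-\rho_1u_1)=0 .
\end{equation}
Hence $\|\xi\|_4\lesssim t$, and we may assume that $\|\xi\|_\infty\le1$. By \eqref{holder} and Lemma \ref{l:phi} for both solutions, we may also assume that $\vt\rho_i\le C/t$ for $i=1,2$. The function $\Pi=|\nabla v_2|+\rho_1\vt$ satisfies, by Lemma \ref{l:rho},
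\begin{equation}\label{Pi}
\|\Pi(t)\|_q\le Cq\min\big\{1/t,\ C_*\|\rho_0\|_q\big\}\qquad(2\le q<\infty),
\end{equation}
with $C_*$ independent of $q$.

\begin{prop}\label{p:energy}
There are a constant $C_*$ and a function $h\in L^1(0,T_1)$ such that the quantity
\[
\mc E=\frac1t\|\xi\|_4^2+C_*\int\rho_2\big(|z|^2+c_v\eta^2\big)
\]
tends to $0$ as $t\to0$, and satisfies
\begin{equation}\label{Eineq}
\mc E'+\|z\|_{H^1}^2\le h\,\mc E+\frac Ct\|\xi\|_4\,\|\Pi\xi\|_4 .
\end{equation}
\end{prop}

\begin{proof}
The functions $\xi,z,\eta$ are continuous, vanish at $t=0$, and belong to $H^1((0,T_1)\times\T^d)$. This justifies the energy identities below. Together with $\|\xi\|_4\lesssim t$, it also gives $\mc E\to0$. Write $a=\|\xi\|_4$ and $D_2=\partial_t+u_2\cdot\nabla$. Put $Q=\sum_i(\rho_i+|\nabla u_i|+|\nabla\theta_i|)$, so that $\|Q\|_4\lesssim t^{-1/20}$.

\emph{Step 1: the density.} We have $\rho_2u_2-\rho_1u_1=u_2\dv\xi+\rho_1\delta u$. The field $u_2\dv\xi-u_2\cdot\nabla\xi-\xi\dv u_2+\xi\cdot\nabla u_2$ is divergence-free, and $u_2\cdot\nabla\xi+\sum_l\xi^l\nabla u_2^l=\nabla(u_2\cdot\xi)$. So \eqref{xieq} becomes
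\[
D_2\xi=\Q\big(\xi\cdot\nabla u_2-\xi\dv u_2-\rho_1\vt\xi-\rho_1z\big)-(\Id-\Q)\sum_l\xi^l\nabla u_2^l .
\]
Since $\Q$ is bounded on $L^2$ and on $L^4$, we deduce
\begin{gather}
\|D_2\xi\|_2\lesssim t^{-1/20}a+\|z\|_4,\label{Dxi}\\
a'\le C\|\nabla w_2\|_\infty\,a+C\|\Pi\xi\|_4+C_*\|z\|_{H^1}.\label{aineq}
\end{gather}

\emph{Step 2: the velocity and the temperature.} For a vector field $\zeta$, let $\mc C(\zeta)_{il}=\partial_i\zeta^l-\dv\zeta\,\delta_{il}$. In the sense of distributions,
\[
\sum_l\partial_l\,\mc C(\zeta)_{il}=0,\qquad\sum_{i,l}\mc C(\zeta)_{il}\,\partial_lu_2^i=\dv(\zeta\cdot\nabla u_2-\zeta\dv u_2).
\]
The matrix $\nabla\xi$ is symmetric, and $\delta P=\nu\vt\dv\xi+\rho_2\eta$. Therefore
\[
\delta\sigma=\tau(z)+2\mu\,\mc C(\vt\xi)+O_*\big(Q|\xi|+\rho_2|\eta|\big).
\]
Moreover, since $\dv\sigma_1=\rho_1\dot u_1$,
\[
\delta(\sigma:\nabla u)=\sigma_1:\nabla z+\dv(\vt\sigma_1\xi)-\vt\rho_1\dot u_1\cdot\xi+\delta\sigma:\nabla u_2 .
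\]
We also have $\delta(\rho\dot f)=\rho_2D_2\delta f+\rho_2\,\delta u\cdot\nabla f_1+\dot f_1\dv\xi$ for $f=u$ and $f=\theta$. These identities give
\begin{align*}
\rho_2D_2z+\mc Lz&=-\dot u_1\dv\xi+\dv O_*\big(Q|\xi|+\rho_2|\eta|\big)\\
&\qquad+O_*\big(\rho_2Q(|z|+|\xi|)+\rho_2|\dot\theta_1||\xi|+\rho_2|D_2\xi|\big),\\
c_v\rho_2D_2\eta-\kappa\Delta\eta&=-c_v\dot\theta_1\dv\xi+\dv O_*\big(Q|\xi|\big)\\
&\qquad+O_*\big(Q|\nabla z|+Q^2|\xi|+\rho_2Q(|z|+|\eta|)+\rho_1|\dot u_1||\xi|\big).
\end{align*}
We bound the three groups of terms on each right-hand side. After an integration by parts, the first has $H^{-1}$ norm $\lesssim k_0a$. The quantities under the divergence have $L^2$ norm $\lesssim t^{-1/20}(a+\|\eta\|_4)$. By \eqref{Dxi}, the last group has $L^{4/3}$ norm $\lesssim k_0a+t^{-1/20}\|(z,\eta)\|_{H^1}$.

Testing with $z$ and $\eta$ thus produces a right-hand side which is
\[
\lesssim\big(k_0a+t^{-1/20}\|(z,\eta)\|_4\big)\|(z,\eta)\|_{H^1}.
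\]
By \eqref{GN4}, the quantity $Y=\int\rho_2(|z|^2+c_v\eta^2)$ satisfies
\begin{equation}\label{Yineq}
Y'+c_*\|(z,\eta)\|_{H^1}^2\lesssim t^{-2/5}Y+(tk_0^2)\frac{a^2}t .
\end{equation}

\emph{Step 3: conclusion.} We have $(a^2/t)'=2aa'/t-a^2/t^2$. By \eqref{aineq} and Young's inequality,
\[
\Big(\frac{a^2}t\Big)'\le C\|\nabla w_2\|_\infty\frac{a^2}t+\frac Ct\,a\,\|\Pi\xi\|_4+C_*\|z\|_{H^1}^2 .
\]
Adding a large multiple of \eqref{Yineq} gives \eqref{Eineq}, with $h=C_*(t^{-2/5}+tk_0^2+\|\nabla w_2\|_\infty)$.
\end{proof}

We measure the distance between the two solutions by
\[
\mc D(t)=\mc E(t)^{1/2}+\|\xi(t)\|_6 .
\]
Define $q(t)=p_0$ if $d=2$, and $q(t)=\frac12K_0\log\frac1t$ if $d=3$. We may assume that $q(t)\ge12$ on $(0,T_1]$. Since $q\log\rho_0\le K_0\log^2\rho_0+q^2/(4K_0)$, assumption \eqref{tail} implies in both dimensions that
\begin{equation}\label{qt}
\|\rho_0\|_{q(t)}\lesssim t^{-1/8}.
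\end{equation}

\begin{lemma}\label{l:start}
For $t\le T_1$ we have $\mc D(t)\le t^{q(t)/24}$.
\end{lemma}

\begin{proof}
Fix $q\ge12$. As $|\xi|\le1$, we have $\|\Pi\xi\|_4\le\|\Pi\|_q\|\xi\|_4^{1-4/q}$. By \eqref{Eineq} and \eqref{Pi},
\[
\mc E'\le h\mc E+C_*q\|\rho_0\|_q\,t^{-2/q}\mc E^{1-2/q}.
\]
Integrating from $0$ gives $\mc E(t)^{2/q}\le C_*\|\rho_0\|_q\,t^{5/6}$, with $C_*$ independent of $q$. For $q=q(t)$ and small $T_1$, we get $\mc E(t)\le t^{q/4}$ by \eqref{qt}. Finally, $\|\xi\|_6\le\|\xi\|_4^{2/3}\le\mc E^{1/3}$, so that $\mc D(t)\le2t^{q/12}\le t^{q/24}$.
\end{proof}

\subsection{A weighted estimate}\label{ss:weighted}

Let $N\ge2$ and $\Lambda\ge\Lambda_0$ be parameters, where $\Lambda_0$ is a large absolute constant. In this subsection $j,l$ are non-negative integers. We set
\[
\xi_j=\Delta_j\xi,\qquad W_j=\exp\Big(-\frac{j+I_j}\Lambda\Big).
\]
By \eqref{Iprop}, we have $e^{-Cj/\Lambda}\le W_j\le1$ and
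\begin{equation}\label{Wprop}
W_j(x)\le C(1+2^j|x-y|)^{1/6}W_j(y),\qquad
\frac{W_j}{W_l}\le\begin{cases}e^{-(j-l)/\Lambda}&\text{if }l\le j,\\2^{(l-j)/8}&\text{if }l>j.\end{cases}
\end{equation}
In particular, $\|W_j(\Phi_j*f)\|_6\le C\|W_jf\|_6$. Fix $C_*$ such that $\|\xi_l\|_6\le C_*2^{-l}$ for all $l$, and define
\[
\mc V^6=\sum_{j\le N}\|W_j\xi_j\|_6^6+\big(C_*N2^{-N}\big)^6 .
\]
Then $\sum_l\|W_l\xi_l\|_6^6\le C\mc V^6$, and
\begin{equation}\label{Vequiv}
\|\xi\|_6\le CNe^{CN/\Lambda}\,\mc V,\qquad\mc V\le CN\big(\|\xi\|_6+C_*2^{-N}\big).
\end{equation}

\begin{prop}\label{p:weighted}
On $(0,T_1]$ we have
\[
\mc V'\le C\Big(\Lambda\ell+\frac N\Lambda\,g_d\Big)\mc V+CN\|\rho_2z\|_6 .
\]
\end{prop}

\begin{proof}
We write $u=u_1$ and $F=F_1$.

\emph{Step 1: the equation in divergence form.} Let $\mc T(\zeta,\zeta')=\zeta\otimes\zeta'+\zeta'\otimes\zeta-(\zeta\cdot\zeta')\Id$. Since $\xi$ is a gradient,
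\[
\dv\mc T(u,\xi)=u\dv\xi+\xi\dv u+\Omega\xi,\qquad\text{where }\Omega_{il}=\partial_lu^i-\partial_iu^l .
\]
We have $\rho_2u_2-\rho_1u_1=u\dv\xi+\rho_1\vt\xi+\vt\xi\dv\xi+\rho_2z$, and $\dv u=\rho_1\vt+F$. So \eqref{xieq} reads
\begin{equation}\label{xidiv}
\partial_t\xi+\Q\dv\mc T(u,\xi)=\Q(\mc M\xi)-\Q(\vt\xi\dv\xi)-\Q(\rho_2z),\qquad\mc M=F\,\Id+\Omega .
\end{equation}
The field $v_1$ is curl-free, so \eqref{W24} gives $\|\mc M\|_{C^{1/4}}\le k$.

\emph{Step 2: a pointwise inequality.} Put $\Xi_l=\Phi_l*|\xi_l|$, so that $|\xi_l|+2^{-l}|\nabla\xi_l|\le C\Xi_l$. Put also $c_{jl}=\min\{1,2^{-(l-j)/4}\}$. We claim that
\begin{equation}\label{point}
|\partial_t\xi_j+S_ju\cdot\nabla\xi_j|\le CA_j\sum_{|l-j|\le3}\Phi_j*|\xi_l|+Ck\sum_lc_{jl}\,\Phi_j*\Xi_l+C\,\Phi_j*|\rho_2z| .
\end{equation}
To prove this, we apply $\Delta_j$ to \eqref{xidiv} and examine the terms in turn.

Consider $\Delta_j\Q\dv\mc T(u,\xi_l)$ at a point $x$. If $|l-j|>3$, the spectral supports allow us to replace $u$ with $u-S_{\max\{j,l\}-3}u$. By \eqref{zyg}, the term is then at most $Ck\,2^{j-\max\{j,l\}}\Phi_j*|\xi_l|$. If $|l-j|\le3$, we subtract from $u$ the constant vector $\bar u=S_ju(x)$. We have $\Q\dv\mc T(\bar u,\xi_l)=\bar u\cdot\nabla\xi_l$, so the contributions of $\bar u$ add up to $S_ju(x)\cdot\nabla\xi_j(x)$. The rest is controlled by the right-hand side of \eqref{point}, because
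\[
|u(y)-\bar u|\le C2^{-j}\big(A_j(x)+k\big)\big(1+2^j|x-y|\big)^2 .
\]

The term $\Delta_j\Q(\mc M\xi_l)$ is at most $Ck\,\Phi_j*|\xi_l|$. When $l>j+3$ we may replace $\mc M$ with $\mc M-S_{l-3}\mc M$, which gains a factor $2^{-l/4}$.

For the quadratic term we need the bounds
\begin{equation}\label{xil}
\vt|\xi_l|\le Ck2^{-l},\qquad|\nabla\vt||\xi_l|\le k2^{-l/2}.
\end{equation}
They follow from $|\xi_l|\le C2^{-l}\Phi_l*|\delta\rho|$ and $\|\nabla\vt\|_\infty\lesssim k_0$. Indeed, $\|\xi_l\|_\infty\lesssim2^{-l(1-d/p_*)}$, which gives the second bound. For the first, we use
\[
\vt(x)|\delta\rho(y)|\le\frac Ct+\|\nabla\vt\|_\infty|x-y||\delta\rho(y)|,\qquad\int\Phi_l(x-y)|x-y||\delta\rho(y)|\,dy\lesssim1 .
\]
Now let $\xi^>=\xi-S_j\xi$, and decompose
\[
\vt\xi\dv\xi=\vt\,\delta\rho\,S_j\xi+\vt\xi^>\dv S_j\xi+\tfrac12\dv\big(\vt\,\mc T(\xi^>,\xi^>)\big)-\tfrac12\mc T(\xi^>,\xi^>)\nabla\vt .
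\]
By \eqref{xil}, the first two terms are at most $Ck\sum_{l\le j}\Xi_l$. Since $|\xi^>|^2\le2\sum_{l>j}|\xi_l|\sum_{n\ge l}|\xi_n|$, we also have
\[
2^j\vt|\xi^>|^2+|\nabla\vt||\xi^>|^2\le Ck\sum_{l>j}2^{-(l-j)/2}|\xi_l| .
\]
This takes care of the last two terms, and \eqref{point} is proved.

\emph{Step 3: integration.} By Proposition \ref{p:mono} and the bound $|\dv S_ju|\le Ck$, for $j\le N$ we have
\begin{align*}
\frac d{dt}\int W_j^6|\xi_j|^6+\frac{ct}\Lambda\int A_j^2W_j^6|\xi_j|^6
&\le C\Big(\ell+\frac N\Lambda g_d\Big)\int W_j^6|\xi_j|^6\\
&\qquad+6\int W_j^6|\xi_j|^5\,|\partial_t\xi_j+S_ju\cdot\nabla\xi_j| .
\end{align*}
We insert \eqref{point} and sum over $j\le N$.

The last term of \eqref{point} contributes at most $CN\mc V^5\|\rho_2z\|_6$. For the middle term, \eqref{Wprop} gives
\[
c_{jl}\|W_j(\Phi_j*\Xi_l)\|_6\le Ce^{-|j-l|/\Lambda}\|W_l\xi_l\|_6 .
\]
By Young's inequality for series, its contribution is at most $C\Lambda k\mc V^6$.

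For the first term we use $|\xi_j|^5\,\Phi_j*|\xi_l|\le|\xi_j|^6+C\,\Phi_j*|\xi_l|^6$. When $|l-j|\le3$, the bounds \eqref{zyg} and \eqref{Wprop} give
\[
\Phi_j*(A_jW_j^6)\le C(A_l+k)W_l^6 .
\]
For $N<l\le N+3$ we use $A_l\le CkN$ and the last term in the definition of $\mc V$. So the first term of \eqref{point} contributes at most
\[
C\sum_{j\le N}\int A_jW_j^6|\xi_j|^6+Ck\mc V^6 .
\]
By Young's inequality, the factor $CA_j$ is at most $ctA_j^2/\Lambda+O(\Lambda/t)$. Its first part is absorbed by the left-hand side. Since $\ell\ge k\ge1/t$, dividing by $6\mc V^5$ ends the proof.
\end{proof}

\subsection{End of the proof of uniqueness}

We combine the two estimates.

\begin{lemma}\label{l:step}
Let $0<t_0<t_1\le T_1$, $N\ge2$, $\Lambda\ge\Lambda_0$ and $q\ge12$. If $\mc D(t_0)\le2^{-N}$, then
\[
\mc D(t_1)\le4\Gamma\,2^{-N}\exp\Big(C\int_{t_0}^{t_1}\Big(\Lambda\ell+\frac N\Lambda g_d+\Gamma^{12/q}\|\Pi\|_q\Big)dt\Big),\qquad\text{where }\Gamma=N^2t_0^{-3}e^{CN/\Lambda}.
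\]
\end{lemma}

\begin{proof}
Let $\mc F=\mc E+(t_0^2\mc V/N)^2$. By \eqref{Vequiv}, if $T_1$ is small then $\mc F(t_0)^{1/2}\le2^{1-N}$, and $\|\xi\|_6^2/t\le\Gamma^2\mc F$ on $[t_0,t_1]$. H\"older's inequality gives
\[
\frac1t\|\xi\|_4\|\Pi\xi\|_4\le\|\Pi\|_q\Big(\frac{\|\xi\|_4^2}t\Big)^{1-6/q}\Big(\frac{\|\xi\|_6^2}t\Big)^{6/q}\le\Gamma^{12/q}\|\Pi\|_q\,\mc F .
\]
Next, $\|\rho_2z\|_6\lesssim t_0^{-1}\|z\|_{H^1}$. So the source term in Proposition \ref{p:weighted} adds to $\mc F'$ at most $C_*t_0\mc F^{1/2}\|z\|_{H^1}\le\mc F+\|z\|_{H^1}^2$. The last term is absorbed by the left-hand side of \eqref{Eineq}. As $h\le\ell$, we obtain
\[
\mc F'\le C\Big(\Lambda\ell+\frac N\Lambda g_d+\Gamma^{12/q}\|\Pi\|_q\Big)\mc F .
\]
We conclude by Gr\"onwall's lemma, since $\mc D\le2\Gamma\mc F^{1/2}$.
\end{proof}

In the two arguments below, $t\le T_1$ and $L=\log(1/t)$. We can make $L$ as large as we wish by reducing $T_1$.

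\subsubsection*{The case $d=2$}
We claim that there are absolute constants $M_0$ and $p_0\ge24M_0$ such that
\begin{equation}\label{iter2}
\mc D(t^2)\le2^{-N}\quad\text{and}\quad N\ge M_0L\qquad\Longrightarrow\qquad\mc D(t)\le2^{-2N/3}.
\end{equation}
Apply Lemma \ref{l:step} on $[t^2,t]$, with $q=p_0$ and $\Lambda=\epsilon N/L$. Here $\epsilon\in(0,1)$ is to be chosen, and $M_0\ge\Lambda_0/\epsilon$. By \eqref{intl} and \eqref{meq},
\[
\int_{t^2}^t\Big(\Lambda\ell+\frac N\Lambda g\Big)ds\le3\epsilon N+\frac L\epsilon,\qquad\Gamma\le N^2t^{-C/\epsilon}.
\]
If $p_0\ge C/\epsilon$, then $\Gamma^{12/p_0}\le N^{1/2}t^{-1/2}$. By \eqref{Pi}, $\int_0^t\|\Pi\|_{p_0}\,ds\le C_*t\le t^{1/2}$. Therefore
\[
\mc D(t)\le2^{-N}\exp\Big(C\big(\epsilon N+L/\epsilon+N^{1/2}\big)\Big).
\]
Choosing first $\epsilon$ small, then $M_0$ large and finally $p_0$ large, we obtain \eqref{iter2}.

By Lemma \ref{l:start}, $\mc D(t^{2^n})\le2^{-2^nM_0L}$ for every $n$. We apply \eqref{iter2} $n$ times. At each step the exponent $N$ is multiplied by $2/3$, while the logarithm of the time is halved, so the condition on $N$ remains true. We arrive at
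\[
\mc D(t)\le2^{-(4/3)^nM_0L}.
\]
Letting $n\to\infty$ gives $\mc D(t)=0$.

\subsubsection*{The case $d=3$}
Let $t\le T_1/2$ and $\sqrt N\ge L$. Apply Lemma \ref{l:step} on $[t,2t]$, with $\Lambda=q=\sqrt N$. Then $\Gamma\le e^{C\sqrt N}$, so $\Gamma^{12/q}\le C$. By \eqref{Pi}, $\|\Pi\|_q\le C\sqrt N/t$. Hence there is an absolute constant $C_1$, which we may assume to be smaller than $L$, such that
\begin{equation}\label{iter3}
\mc D(t)\le2^{-N}\quad\text{and}\quad\sqrt N\ge L\qquad\Longrightarrow\qquad\mc D(2t)\le2^{-N+C_1\sqrt N}\le2^{-(\sqrt N-C_1)^2}.
\end{equation}
Now fix $t\le T_1$. By Lemma \ref{l:start}, $\mc D(2^{-n}t)\le2^{-N_n}$, where $\sqrt{N_n}=\sqrt{K_0/48}\,(L+n\log2)$. We choose $K_0$ so large that
\[
\sqrt{N_n}\ge L+n\log2+2C_1n .
\]
Then \eqref{iter3} can be applied $n$ times, and it yields $\mc D(t)\le2^{-(C_1n)^2}$. Again $\mc D(t)=0$.

\medskip
In both cases the two solutions coincide on $[0,T_1]$. Suppose that they coincide up to a time $t^*>0$. After a shift by $t^*$, they are Hoff solutions with a common datum, which satisfies \eqref{N0} and has bounded density. So they coincide a little longer. This proves uniqueness on the whole interval of existence. \qed

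\section{Propagation of singularities and global solutions}\label{s:flow}

\subsection{The flow}

The velocity is continuous, so integral curves exist. Let $X,Y$ be two of them, lifted to $\R^d$, and let $r=|X-Y|$. By \eqref{zyg}, \eqref{W24} and \eqref{Pbound}, the log-Lipschitz norm of $u$ is integrable away from $t=0$. Thus $r$ vanishes either everywhere or nowhere on $(0,T]$, and the flow between two positive times is bi-H\"older. Only the initial time needs an argument.

\begin{lemma}\label{l:flow}
If $p_0$ and $K_0$ are large enough, there is $r_*>0$ such that $r(0)^4\le r(t)\le r(0)^{1/4}$ on $[0,T_1]$ whenever $r(0)\le r_*$.
\end{lemma}

\begin{proof}
We may assume that $r>0$ on $(0,T_1]$. Put $j(t)=\log_2(1/r(t))$. Fix $t_0\le T_1$, and write $L=\log(1/t_0)$, $q=q(t_0)$ and $J=j(t_0)$.

\emph{Step 1: if $J\ge qL/12$, then $J/2\le j\le2J$ on $[t_0,T_1]$.} As long as these bounds hold, \eqref{zyg} gives $|j'|\le C(A_j(X)+k)$. By Proposition \ref{p:mono}, \eqref{zyg} and \eqref{Iprop},
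\[
\frac d{dt}\,I_{j(t)}(t,X(t))\ge ctA_j^2-C\ell-Cjg_d-C(A_j+k)\ge ct|j'|^2-C\ell-CJg_d .
\]
We integrate this inequality and use $0\le I_j\le CJ$. By the Cauchy--Schwarz inequality,
\[
|j(t)-J|^2\le L\int_{t_0}^ts|j'|^2\,ds\le CL\big(J+L+(d-2)JL\big).
\]
The right-hand side is at most $CJ^2/p_0$ if $d=2$, and at most $CJ^2/K_0$ if $d=3$. The claim follows by continuity.

\emph{Step 2: the interval $[0,t_0]$.} Morrey's inequality gives $|r'|\le\|\nabla w\|_\infty r+C\|\nabla v\|_q\,r^{1-d/q}$. By Lemma \ref{l:rho} and \eqref{qt}, $\|\nabla v\|_q\lesssim qt_0^{-1/8}$. For small $T_1$ we deduce that
\[
\tfrac12r(0)^{d/q}-t_0^{3/4}\le r^{d/q}\le2r(0)^{d/q}+t_0^{3/4}\qquad\text{on }[0,t_0].
\]
If $r(0)=0$, then Step 1 applies and gives $j(T_1)\ge qL/24$. This is absurd as $t_0\to0$. If $r(0)$ is positive and small, choose $t_0$ such that $r(0)^{d/q(t_0)}=t_0^{1/2}$. Then $t_0\le r^{d/q}\le t_0^{1/4}$ on $[0,t_0]$. This means that $j(0)/2\le j\le2j(0)$ there, and it implies $J\ge qL/12$. Step 1 completes the proof.
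\end{proof}

By Lemma \ref{l:flow}, the integral curves are unique, and each $\psi(t,\cdot)$ is injective and bi-H\"older. It is onto, being homotopic to the identity.

We now use the superposition principle \cite[Theorem 8.2.1]{AGS}: a non-negative solution of the continuity equation with bounded velocity is the family of time marginals of a measure on integral curves. As these curves are unique, $\psi(t,\cdot)$ pushes $\rho_0\,dy$ forward to $\rho(t)\,dx$.

Mollify \eqref{vol} in space. By \cite{DL}, the commutator tends to zero in $L^1_T(L^2)$, hence in $L^1(\rho\,dx\,dt)$. We may therefore compose with $\psi$ and pass to the limit. Solving the resulting linear differential equation gives \eqref{repr}, with
\begin{equation}\label{ab}
\mf a(t,y)=\exp\int_0^tF(s,\psi(s,y))\,ds,\qquad\mf b(t,y)=\int_0^t\frac{\mf a(t,y)}{\mf a(s,y)}\,\vt(s,\psi(s,y))\,ds .
\end{equation}
These functions are continuous, because $F\in L^1_T(C^0)$. The proof of Theorem \ref{th:main} is complete. \qed

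\subsection{Proof of Theorem \ref{th:global}}

Consider the solution on $[0,T]$, with $T=T(B)$. We write $o(1)$ for quantities which tend to zero with $E(0)$, uniformly among data with $\mc N_0\le B$.

By \eqref{Edec}, Proposition \ref{p:apriori} and \eqref{holder}, we have $\|\rho-1\|_4+\|(u,\theta-1)\|_\infty=o(1)$ on $[0,T]$. Hence $\|v\|_{W^{1,4}}+\|w\|_\infty=o(1)$. By \eqref{GN} and \eqref{W24},
\begin{equation}\label{small}
\int_0^T\Big(\|\nabla(w,\theta)\|_\infty+\|F+1/\nu\|_\infty\Big)dt=o(1).
\end{equation}
So there is $t_1\in[T/4,T/2]$ with $\|(u,\theta-1)(t_1)\|_{W^{1,4}}=o(1)$. Moreover, \eqref{repr} and \eqref{ab} give
\begin{equation}\label{relax}
\frac1{\rho(t_1,\psi(t_1,y))}=\frac{e^{-t_1/\nu}}{\rho_0(y)}+1-e^{-t_1/\nu}+o(1).
\end{equation}
Consequently there is $R=R(B)\ge2$ such that, for small $\varepsilon$, the state at the time $t_1$ belongs to
\[
\mc S=\big\{1/R\le\rho\le R,\quad\theta\ge1/2,\quad\|(u,\theta-1)\|_{W^{1,4}}\le1,\quad E\le\varepsilon\big\}.
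\]

All the elements of $\mc S$ satisfy \eqref{tail} and $\mc N_0\le B'$, for some $B'=B'(R)$. We repeat the argument with $B'$ in place of $B$. For a datum in $\mc S$, the main part of the right-hand side of \eqref{relax} lies in a fixed compact subset of $(1/R,R)$. Hence, if $\varepsilon$ is small, a solution which starts in $\mc S$ exists for a time $T(B')$, and is again in $\mc S$ at some time between $T(B')/4$ and $T(B')/2$.

We iterate this step. By uniqueness, successive solutions agree on their overlaps, and they define a Hoff solution on every bounded interval. Lemma \ref{l:rho} bounds $\rho$ and $1/\rho$ during each step. Finally, \eqref{small} holds at each step, and \eqref{ab} gives $\mf a(t,y)\le C_*e^{-t/(2\nu)}$. \qed

\appendix

\section{A one-dimensional inequality}\label{app}

\begin{lemma}\label{l:line}
For every measurable $f:[0,\pi]\to[0,1]$,
\[
\int_0^\pi\!\!\int_0^\pi\sin\big(2|\varphi-\varphi'|\big)\big(1-f(\varphi)\big)f(\varphi')\,d\varphi\,d\varphi'\ge0 .
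\]
\end{lemma}

\begin{proof}
For $s\in[0,2\pi]$, put $g(s)=2f(s/2)-1\in[-1,1]$ and
\[
x(s)=\mc Gg(s):=\frac12\int_0^{2\pi}\sin|s-s'|\,g(s')\,ds' .
\]
The operator $\mc G$ is symmetric, and $\mc G1=1-\cos s$. The double integral therefore equals $\frac18\big(2\pi-\int_0^{2\pi}xg\big)$, and we must show that $\int_0^{2\pi}xg\le2\pi$.

We have $x''+x=g$, $x(2\pi)=-x(0)$ and $x'(2\pi)=-x'(0)$. Extend $x$ and $g$ to $\R$ so that they change sign under translation by $2\pi$. Then $x$ is the only solution of $x''+x=g$ with this symmetry. Hence the relation $x=\mc Gg$ is preserved by translations, and so is the integral of $xg$ over a period.

The function $x$ has a zero, and its zero set is $2\pi$-periodic. On each component of $\{x\ne0\}$ we have $\int xg=\int(x^2-x'^2)$. By Wirtinger's inequality, this is non-positive when the component has length at most $\pi$. At most one component in each period is longer. If there is none, we are done. Otherwise, after a translation, it is the interval $(0,b)$, with $\pi<b\le2\pi$. As $x$ has constant sign there,
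\[
\int_0^{2\pi}xg\le\int_0^bxg\le\Big|\int_0^bx\Big|=\Big|\int_0^{2\pi}g\;\mc G\one_{(0,b)}\Big|\le\int_0^{2\pi}\big|\mc G\one_{(0,b)}\big| .
\]
The function $\mc G\one_{(0,b)}$ equals $1-\frac12\cos s-\frac12\cos(b-s)\ge0$ on $[0,b]$, and $\sin\frac b2\,\sin(s-\frac b2)$ on $[b,2\pi]$. So the last integral is
\[
b-\sin b+2\sin\tfrac b2\,\big(1+\cos\tfrac b2\big)=b+2\sin\big(\pi-\tfrac b2\big)\le2\pi .\qedhere
\]
\end{proof}

\end{document}
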